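\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\bG}{\overline G}
\newcommand{\bL}{\overline L}
\newcommand{\res}{\operatorname{res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\EP}{\operatorname{EP}}
\newcommand{\cInd}{\operatorname{c-Ind}}

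\title{Discrete series and the depth-$r$ Bernstein center\\ from finite character tables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field and let $r\geq0$ be an integer. From the character tables of the depth-$r$ quotients of the facet stabilizers we construct a positive definite lattice with a degree function. We prove that the discrete series representations of depth at most $r$ correspond exactly to the vectors of norm one and positive degree. The vector gives the formal degree and the elliptic character values. No condition is imposed on the group or on the residual characteristic. Using the recent theorem that supercuspidal representations are compactly induced, we also identify the supercuspidal vectors. This describes the depth-$r$ Bernstein center in terms of finitely many character tables.
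\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Main results}
Let $G$ be a connected reductive group over a non-archimedean local field $k$ of any characteristic, and fix $r\in\Z_{\geq0}$. When $G$ is split and simply connected, Bhattacharya and Chen \cite{BC} express the depth-$r$ Bernstein center $\ZZ^r(G)$ as a limit of infinite-dimensional Hecke algebras indexed by the standard parahoric subgroups $P$. They also construct elements of $\ZZ^r(G)$ from functions on the finite groups $P/P_r^+$. These elements recover one coarse invariant of an irreducible representation, its Deligne--Lusztig parameter. We ask how much of the spectrum the finite groups determine. The answer is that their character tables determine every discrete series representation of depth at most $r$ individually. Together with the tables for the Levi subgroups, they determine $\ZZ^r(G)$.

We need some notation. Let $A_G$ be the maximal split central torus, let $\varpi$ be a uniformizer, and put
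\[
\Lambda=\Lambda_G=\{\lambda(\varpi):\lambda\in X_*(A_G)\},\qquad \bG=G(k)/\Lambda .
\]
Every irreducible representation of $G(k)$ has an unramified twist that factors through $\bG$, and $\bG=G(k)$ if $G$ is semisimple. Fix a Haar measure $\mu$ on $\bG$. For a facet $\sigma$ of the reduced building $\X$, let $K_\sigma\subset\bG$ be its stabilizer and $\varepsilon_\sigma:K_\sigma\to\{\pm1\}$ the orientation character. Let $U_\sigma\subset K_\sigma$ be the congruence subgroup of level $r$. For split $G$ it is the group $P_r^+$ of \cite{BC}. The quotient $K_\sigma/U_\sigma$ is finite.

Let $L^r(G)$ be the group of $\bG$-invariant families $a=(a_\sigma)$ of virtual characters of the groups $K_\sigma/U_\sigma$ that are compatible under taking invariants (Definition \ref{defL}). In the setting of \cite{BC} this is the limit of character groups
\[
L^r(G)=\lim_{P}\ \Z[\operatorname{Irr}(P/P_r^+)] .
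\]
Choose a set $\cS$ of representatives for the finitely many orbits of facets. Writing $(\,,\,)_{K}$ for the usual inner product of characters of $K$, define
\begin{equation}\label{form}
\langle a,b\rangle=\sum_{\sigma\in\cS}(-1)^{\dim\sigma}(\varepsilon_\sigma a_\sigma,b_\sigma)_{K_\sigma},
\qquad
\deg a=\sum_{\sigma\in\cS}(-1)^{\dim\sigma}\frac{a_\sigma(1)}{\mu(K_\sigma)} .
\end{equation}
Let $\bL^r(G)$ be the quotient of $L^r(G)$ by the radical of this form. A representation $V$ of $\bG$ of finite length defines $\res V=(V^{U_\sigma})_\sigma\in L^r(G)$. We write $[V]$ for its class in $\bL^r(G)$.

\begin{theorem}\label{main1}
The form \eqref{form} is positive definite on $\bL^r(G)$, and $\deg$ factors through $\bL^r(G)$. The map $\pi\mapsto[\pi]$ is a bijection
\[
\left\{\begin{array}{c}\text{irreducible square-integrable}\\ \text{representations of $\bG$ of depth $\leq r$}\end{array}\right\}
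\xrightarrow{\ \sim\ }
D^r(G):=\{a\in\bL^r(G):\langle a,a\rangle=1,\ \deg a>0\}.
\]
The representation $\pi_a$ corresponding to $a$ has formal degree $\deg a$. Its character at a regular semisimple elliptic element $\gamma$ is
\begin{equation}\label{char}
\Theta_{\pi_a}(\gamma)=\sum_{\sigma:\ \gamma\sigma=\sigma}(-1)^{\dim\sigma}\varepsilon_\sigma(\gamma)\,a_\sigma(\gamma),
\end{equation}
where $(a_\sigma)$ is any lift of $a$ to $L^r(G)$.
\end{theorem}

Theorem \ref{main1} is proved in Section \ref{secds}. Surjectivity is an existence statement: an integral solution of finitely many linear equations, one quadratic equation and one inequality always comes from a discrete series representation. The difficulty is that an element of $L^r(G)$ is only a list of multiplicities. It contains no gluing data from which to build a representation of $\bG$. The following result, proved in Section \ref{seclimit}, overcomes this.

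\begin{theorem}\label{main2}
Every $a\in L^r(G)\otimes\C$ is the restriction of an invariant distribution on $\bG$. The vectors $\res\pi$, for $\pi$ irreducible, span $L^r(G)\otimes\Q$.
\end{theorem}

The distribution is a limit of Euler characteristic integrals over the building. The main step is to show that these integrals stabilize (Theorem \ref{stab}).

We turn to the center. Call $b\in L^r(G)$ \emph{effective} if every $b_\sigma$ is the character of a representation, and put
\[
C^r(G)=\{a\in D^r(G):\langle a,b\rangle\geq0\text{ for every effective }b\}.
\]
For a Levi subgroup $M$, let $X(M)$ be the torus of unramified characters of $M(k)$ and let $X_\Lambda(M)$ be the finite subgroup of those trivial on $\Lambda_M$. Put $\mathrm W_M=N_{G(k)}(M)/M(k)$. The finite groups $X_\Lambda(M)$ and $\mathrm W_M$ act on the character tables attached to $M$, by twisting and by conjugation respectively.

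\begin{theorem}\label{main3}
The representation $\pi_a$ is supercuspidal if and only if $a\in C^r(G)$. There is an algebra isomorphism
\[
\ZZ^r(G)\ \cong\ \prod_M\ \C\big[C^r(M)\times X(M)\big]^{X_\Lambda(M)\rtimes\mathrm W_M},
\]
where $M$ runs over the conjugacy classes of Levi subgroups and $\C[\,\cdot\,]$ denotes regular functions.
\end{theorem}

Theorem \ref{main3} is proved in Section \ref{seccenter}. Its proof uses the theorem of the recent preprint \cite{Types} that every irreducible supercuspidal representation is compactly induced. Theorems \ref{main1} and \ref{main2} use neither that preprint nor any construction of types.

\subsection{Earlier work}
For tame groups with $p$ prime to the order of the Weyl group, types for all Bernstein components are provided by \cite{Fi}. The preprints \cite{Types,Constr} treat supercuspidal representations without restriction, and \cite{Types} reduces their classification in bounded depth to tests on finite groups. Theorem \ref{main1} covers the whole discrete series, and its only input is character tables.

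The form and the degree in \eqref{form} come from the resolutions of Schneider and Stuhler \cite{SS}. When $a=\res\pi$ for a given $\pi$, the formal degree formula and \eqref{char} are also theirs; see \cite{MS1} as well. We use the homological orthogonality relations of Meyer \cite{Me} and Opdam--Solleveld \cite{OS2}.

The idea of recognizing discrete series as unit vectors is not new. V.~Lafforgue \cite{La} used it for real groups. For affine Hecke algebras it was developed by Opdam--Solleveld \cite{OS1} and Ciubotaru--Opdam \cite{CO}, following Reeder \cite{Re}. These papers are the closest precedents for Theorem \ref{main1}.

The relation between compact open subgroups and the cocenter or $K_0$ of the Hecke algebra is studied in \cite{HN,Dat,CH,HK,BL}. Theorem \ref{main2} shows that the compatibility relations at the single level $r$ already suffice. The cancellation in its proof is modelled on \cite{BKV,BC}.

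\subsection{Scope of the results}
The character tables of the groups $K_\sigma/U_\sigma$ are not known in closed form in general. Our theorems therefore give a finite procedure for each $G$ and $r$, rather than a list. They do not determine the cuspidal support of a non-supercuspidal $\pi_a$. We also do not prove the stability conjecture of \cite{BC}; see \cite{BLi} for recent progress on it.

\subsection{Organization}
Section \ref{seclimit} defines $L^r(G)$ and proves Theorem \ref{main2}. Section \ref{secds} studies the form \eqref{form} and classifies the discrete series. Section \ref{seccenter} treats supercuspidal vectors, the Bernstein center and Deligne--Lusztig parameters.

\section{A limit description of depth-$r$ characters}\label{seclimit}
All representations are smooth and complex, and $\HH=C_c^\infty(\bG)$. The group $\bG$ acts on $\X$ with compact open stabilizers. We write $K_y$ for the stabilizer of a point $y$ and $\sigma(y)$ for the facet containing $y$. Any two facets lie in an apartment. The intersection of two apartments is an intersection of half-apartments, and some element of $G(k)$ maps the first apartment to the second while fixing this intersection pointwise \cite[\S7.4]{BT}.

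We use the compact open subgroups $U_y^{(s)}$, for $y\in\X$ and $s\in\R_{\geq0}$, of \cite[I.2]{SS} and \cite[\S5]{MS2}. We identify them with their images in $\bG$. For split $G$ they are the Moy--Prasad groups $G_{y,s+}$. We need the following standard properties.
\begin{enumerate}
\item[(U1)] We have $U_y^{(s)}\subset K_y$, $\ gU_y^{(s)}g^{-1}=U_{gy}^{(s)}$ and $[U_y^{(s)},U_y^{(t)}]\subset U_y^{(s+t)}$. For fixed $y$ these groups decrease with $s$, form a basis of neighborhoods of $1$, and satisfy $U_y^{(s)}=\bigcup_{t>s}U_y^{(t)}$.
\item[(U2)] Let $\A$ be an apartment. For $y\in\A$, the group $U_y^{(s)}$ is generated by a group $H_{s+}$, independent of $y\in\A$ and decreasing with $s$, and by the affine root groups $U_\psi$ with $\psi(y)>s$. The fixed points of $U_\psi$ in $\A$ form the half-apartment $\psi\geq0$. The constant terms of the affine roots with a given gradient form a discrete subset of $\R$ with bounded gaps.
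\item[(U3)] For integral $s$, the group $U_y^{(s)}$ depends only on $\sigma(y)$ and fixes the closure of $\sigma(y)$ pointwise. We put $U_\sigma=U_y^{(r)}$ for $y\in\sigma$. Then $U_\tau\subset U_\sigma$ whenever $\tau\subset\bar\sigma$.
\end{enumerate}
An irreducible representation $V$ is said to have \emph{depth $\leq r$} if $V^{U_\sigma}\neq0$ for some $\sigma$.

\begin{definition}\label{defL}
The group $L^r=L^r(G)$ consists of the families $a=(a_\sigma)$, indexed by all facets, in which $a_\sigma$ is a virtual character of $K_\sigma/U_\sigma$ and the following hold.
\begin{enumerate}
\item[(L1)] $a_{g\sigma}(ghg^{-1})=a_\sigma(h)$ for $g\in\bG$ and $h\in K_\sigma$.
\item[(L2)] If $\tau\subset\bar\sigma$ and $h\in K_\sigma\cap K_\tau$, then $a_\sigma(h)$ is the average of $a_\tau(hu)$ over $u\in U_\sigma$.
\end{enumerate}
\end{definition}

Condition (L2) says that $a_\sigma$ agrees on $K_\sigma\cap K_\tau$ with the $U_\sigma$-invariants of $a_\tau$. Hence $\res V\in L^r$ for every $V$ of finite length.

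\begin{remark}\label{tables}
The finite data that we use are the following.
\begin{itemize}
\item For each $\sigma\in\cS$: the character table of $K_\sigma/U_\sigma$, with $\varepsilon_\sigma$ marked.
\item For each orbit of pairs $\tau\subset\bar\sigma$: the character table of $(K_\sigma\cap K_\tau)/U_\tau$, and the maps from its conjugacy classes to those of $K_\tau/U_\tau$ and $K_\sigma/U_\sigma$.
\end{itemize}
These data present $L^r$ as the kernel of an integer matrix. They determine the form \eqref{form}, which is symmetric and $\Z$-valued. They also determine $\deg$ up to the normalization of $\mu$, because
\[
\frac{\mu(K_\tau)}{\mu(K_\sigma)}=\frac{|K_\tau/U_\tau|}{|K_\sigma/U_\sigma|\,|U_\sigma/U_\tau|}.
\]
\end{remark}

\subsection{Stabilization}
A function $\varphi$ on a compact polyhedron is \emph{constructible} if it is constant on the cells of a finite partition into relatively open convex polytopes. Its Euler integral is
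\[
\int\varphi\,d\chi=\sum_c(-1)^{\dim c}\varphi(c),
\]
the sum being over the cells. This is independent of the partition, and Fubini's theorem holds for piecewise affine maps \cite{Sch}. A half-open interval has Euler integral $0$.

\begin{lemma}\label{fixed}
For every compact open subgroup $U\subset\bG$, the fixed set $\X^U$ is a finite subcomplex of the barycentric subdivision of $\X$.
\end{lemma}
\begin{proof}
An element that fixes a point of an open simplex of the subdivision fixes the whole closed simplex. So $\X^U$ is a subcomplex, and it remains to show that it is bounded. Choose $x$ and $n$ with $U_x^{(n)}\subset U$. Let $y\in\X^U$ and take an apartment containing $x$ and $y$. For each root $\alpha$ there is an affine root $\psi$ of gradient $\alpha$ with $n<\psi(x)\leq n+n_0$, where $n_0$ depends only on $G$. Then $U_\psi\subset U$, so $\psi(y)\geq0$. Thus $\alpha(y-x)\geq-n-n_0$ for all $\alpha$.
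\end{proof}

Fix $a\in L^r\otimes\C$. For $f\in\HH$ and $y\in\X$ put
\[
\Psi_f(y)=\int_{K_y}f(h)\,a_{\sigma(y)}(h)\,d\mu(h).
\]
This function is constant on the open simplices of the barycentric subdivision. We may therefore define
\[
\nu_a^U(f)=\int_{\X^U}\Psi_f\,d\chi .
\]

\begin{theorem}\label{stab}
For each $f\in\HH$, the number $\nu_a^U(f)$ is independent of $U$ once $U$ is small enough. The limit $\nu_a$ is an invariant distribution. If $f$ is supported on $K_\sigma$ and is $U_\sigma$-invariant, then
\begin{equation}\label{restr}
\nu_a(f)=\int_{K_\sigma}f\,a_\sigma\,d\mu .
\end{equation}
\end{theorem}

The proof uses coordinates on $\X$ centered at a point $x$, which we now fix. The group $G(k)$ acts transitively on the pairs $(\A,\Delta)$ consisting of an apartment and a basis of its root system. The stabilizer of a pair fixes each element of $\Delta$. We can therefore number all bases $\Delta=\{\alpha_1,\dots,\alpha_\ell\}$ in a $G(k)$-invariant way. Let $\omega_1,\dots,\omega_\ell$ be the dual basis.

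Call $(\A,\Delta)$ \emph{adapted to} $y$ if $x,y\in\A$ and $y-x$ is dominant. Using an adapted pair, put
\[
c_i(y)=\alpha_i(y-x),\qquad p_{i,\epsilon}(y)=y-\epsilon\omega_i\quad(0<\epsilon<c_i(y)).
\]

\begin{lemma}\label{coords}
These definitions do not depend on the adapted pair. The map $c=(c_i):\X\to\R_{\geq0}^\ell$ is $K_x$-invariant, proper and piecewise affine, with finite fibers. The maps $p_{i,\epsilon}$ commute with $K_x$.
\end{lemma}
\begin{proof}
Two adapted bases in the same apartment differ by a Weyl group element that fixes $y-x$. Such an element is a product of simple reflections $s_j$ with $c_j(y)=0$, so it fixes $\omega_i$ whenever $c_i(y)>0$. This gives independence of $\Delta$.

For every positive root $\alpha$ we have $0\leq\alpha(p_{i,\epsilon}(y)-x)\leq\alpha(y-x)$. So $p_{i,\epsilon}(y)$ lies in every half-apartment of $\A$ containing $x$ and $y$. It therefore lies in $\A\cap\A'$ for any other apartment $\A'$ containing $x$ and $y$. Applying an element that maps $\A$ to $\A'$ and fixes $\A\cap\A'$ gives independence of $\A$.

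The assertions about $K_x$ follow by transport of structure. On a closed facet, $c$ is the restriction of the map folding an apartment onto a Weyl chamber. Finally, $c(y)$ determines the distance from $x$ to $y$, and $\X$ is locally finite. This gives the remaining assertions.
\end{proof}

The next lemma is where (L2) enters.

\begin{lemma}\label{local}
Let $n\in\Z_{\geq0}$. Let $f$ be supported on $K_x$ and right invariant under $U_x^{(r+n)}$. Let $\lambda\in\R^\ell_{\geq0}$ satisfy $\lambda_i>n$, and let $e_i$ be the $i$-th standard basis vector. For all sufficiently small $\epsilon>0$, the map $y\mapsto y'=p_{i,\epsilon}(y)$ is a bijection $c^{-1}(\lambda)\to c^{-1}(\lambda-\epsilon e_i)$, and
\[
K_x\cap K_y=K_x\cap K_{y'},\qquad \Psi_f(y)=\Psi_f(y').
\]
\end{lemma}
\begin{proof}
A point $z$ with $c(z)=\lambda-\epsilon e_i$ is the image of $z+\epsilon\omega_i$, computed in a pair adapted to $z$. So the map is surjective. It is injective for small $\epsilon$ because $c^{-1}(\lambda)$ is finite. Being a $K_x$-equivariant bijection, it preserves stabilizers in $K_x$. Write $J=K_x\cap K_y=K_x\cap K_{y'}$.

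Fix a pair adapted to $y$, and put $\tau=\sigma(y)$ and $\sigma=\sigma(y')$. For small $\epsilon$ we have $\tau\subset\bar\sigma$, and every affine root with $\psi(y')>r$ satisfies $\psi(y)\geq r$. Consider such a $\psi$, with gradient $\alpha$. If $\psi(y)>r$, then $U_\psi\subset U_\tau$. If $\psi(y)=r$, then $\alpha(\omega_i)<0$. So $\alpha$ is a negative root involving $\alpha_i$, and
\[
\psi(x)=r-\alpha(y-x)\geq r+\lambda_i>r+n .
\]
In this case $U_\psi$ lies in $N:=U_\sigma\cap U_x^{(r+n)}$. By (U2), the group $U_\sigma$ is generated by $U_\tau$ and $N$. Since $U_\tau$ is normal in $U_\sigma$, we get $U_\sigma=NU_\tau$.

We have $N\subset J\subset K_\sigma\cap K_\tau$. For $h\in J$, condition (L2) now says that $a_\sigma(h)$ is the average of $a_\tau(hu)$ over $u\in N$. The function $f$ is right $N$-invariant and is supported on $K_x$. Hence
\[
\Psi_f(y')=\int_Jf\,a_\sigma\,d\mu=\int_Jf\,a_\tau\,d\mu=\Psi_f(y).\qedhere
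\]
\end{proof}

\begin{proposition}\label{box}
Let $f$ and $n$ be as in Lemma \ref{local}, and put $B=c^{-1}([0,n]^\ell)$. If $U$ fixes $B$ pointwise, then $\nu_a^U(f)=\int_B\Psi_f\,d\chi$.
\end{proposition}
\begin{proof}
Put
\[
\Phi(\lambda)=\sum_{y\in\X^U,\ c(y)=\lambda}\Psi_f(y).
\]
This is a constructible function with bounded support. By Fubini's theorem $\nu^U_a(f)=\int\Phi\,d\chi$, and the integral of $\Phi$ over $[0,n]^\ell$ is $\int_B\Psi_f\,d\chi$. The complement of $[0,n]^\ell$ in $\R^\ell_{\geq0}$ is the disjoint union of the sets
\[
T_i=\{\lambda:\lambda_j\leq n\text{ for }j<i,\ \lambda_i>n\}.
\]
It suffices to show that the integral of $\Phi$ over each $T_i$ vanishes.

Since $x\in B$, we have $U\subset K_x$. So in Lemma \ref{local} the group $U$ fixes $y$ if and only if it fixes $y'$. That lemma therefore gives $\Phi(\lambda-\epsilon e_i)=\Phi(\lambda)$ for $\lambda\in T_i$ and small $\epsilon>0$. Fix all coordinates except $\lambda_i$. Then $\Phi$ is a left-continuous step function of $\lambda_i\in(n,\infty)$ with bounded support. It is thus a finite combination of characteristic functions of half-open intervals, and its Euler integral is $0$. Another application of Fubini's theorem finishes the proof.
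\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
An element fixes a point of $\X$ exactly when its eigenvalues in the adjoint representation have absolute value $1$. So $\bigcup_xK_x$ is open and closed in $\bG$. Any $f\in\HH$ is therefore a finite sum of functions supported either outside this union or on a single $K_x$. In the first case $\Psi_f=0$. In the second case Proposition \ref{box} applies for some $n$, and every sufficiently small $U$ fixes $B$. This proves stabilization.

Put ${}^gf(h)=f(g^{-1}hg)$. By (L1) we have $\Psi_{{}^gf}(gy)=\Psi_f(y)$, so $\nu_a^{gUg^{-1}}({}^gf)=\nu_a^U(f)$. Hence $\nu_a$ is invariant.

For \eqref{restr}, let $x$ be the barycenter of $\sigma$, so that $K_x=K_\sigma$. Apply Proposition \ref{box} with $n=0$, in which case $B=\{x\}$.
\end{proof}

\subsection{Irreducible representations span the limit}
Kazhdan's density theorem states that if $f\in C_c^\infty(G(k))$ has trace zero in every irreducible representation, then $f$ is a finite sum of functions of the form $h-{}^gh$. See \cite{Ka} in characteristic zero and \cite{HL} in any characteristic.

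\begin{lemma}\label{density}
The same statement holds for $\bG$.
\end{lemma}
\begin{proof}
Let $G^1\subset G(k)$ be the common kernel of the unramified characters. Then $\Lambda$ embeds with finite index in the lattice $G(k)/G^1$. Twisting by the characters of $G(k)/G^1\Lambda$, we may assume that $f$ is supported on the image of one coset $gG^1$. Lift $f$ to a function $\tilde f$ on $gG^1$.

Every irreducible representation of $G(k)$ has the form $\pi\otimes\eta$, with $\pi$ trivial on $\Lambda$ and $\eta$ unramified. Its trace on $\tilde f$ is $\eta(g)\tr\pi(f)=0$. Now apply the density theorem to $\tilde f$ and sum over the translates by $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The first assertion is Theorem \ref{stab}. By \eqref{restr}, every linear form on $L^r\otimes\C$ can be written as
\[
a\longmapsto\sum_{\sigma\in\cS}\int_{K_\sigma}f_\sigma a_\sigma\,d\mu=\nu_a(f),\qquad f=\sum_{\sigma\in\cS}f_\sigma,
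\]
with $f_\sigma$ a function on $K_\sigma/U_\sigma$. Its value at $\res\pi$ is $\tr\pi(f)$. Suppose that this vanishes for every irreducible $\pi$. By Lemma \ref{density}, every invariant distribution then vanishes on $f$, so the linear form is zero. Hence the vectors $\res\pi$ span $L^r\otimes\C$. As they lie in $L^r$, they span $L^r\otimes\Q$.
\end{proof}

\section{A description of the depth-$r$ discrete series}\label{secds}

\subsection{Positivity of the form}
\begin{proposition}\label{positive}
\begin{enumerate}
\item If $I$ is a representation of $\bG$ parabolically induced from an irreducible representation of a proper Levi subgroup, then $\res I$ lies in the radical of $\langle\,,\,\rangle$.
\item The form $\langle\,,\,\rangle$ is positive semidefinite on $L^r$.
\item Let $\pi$ be irreducible square-integrable of depth $\leq r$, and let $\pi'$ be irreducible tempered. Then $\langle\res\pi,\res\pi'\rangle$ is $1$ if $\pi\cong\pi'$ and $0$ otherwise.
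\end{enumerate}
\end{proposition}

We recall two results. First, let $V$ be irreducible of depth $\leq r$. By \cite[Theorem II.3.1]{SS} and \cite[Theorem 2.4]{MS1}, it has a resolution whose $i$-th term is
\[
\bigoplus_{\sigma\in\cS,\ \dim\sigma=i}\cInd_{K_\sigma}^{\bG}\big(V^{U_\sigma}\otimes\varepsilon_\sigma\big).
\]
These are projective representations of $\bG$. For $V'$ of finite length, Frobenius reciprocity gives
\begin{equation}\label{EP}
\langle\res V,\res V'\rangle=\EP(V,V'):=\sum_i(-1)^i\dim\Ext^i_{\bG}(V,V').
\end{equation}

Second, let $\delta$ be a unitary discrete series representation of a Levi subgroup $M(k)$. The constituents $\pi_\rho$ of the induced representation are indexed by the irreducible representations $\rho$ of a twisted group algebra of the finite $R$-group $\mathfrak R$. By \cite[Theorems 2 and 3]{OS2}, there is a real representation $E$ of $\mathfrak R$, of dimension $\dim A_M$, such that
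\begin{equation}\label{OS}
\Ext^i_{G(k)}(\pi_\rho,\pi_{\rho'})\cong\big(\Hom_\C(\rho',\rho)\otimes{\textstyle\bigwedge^i}E^*\big)^{\mathfrak R}.
\end{equation}
Moreover, all $\Ext$ groups vanish between tempered representations arising from non-conjugate pairs $(M,\delta)$.

\begin{lemma}\label{kunneth}
For representations $V,V'$ of $\bG$ there is a graded isomorphism
\[
\Ext^*_{G(k)}(V,V')\cong\Ext^*_{\bG}(V,V')\otimes{\textstyle\bigwedge^*}\Hom(\Lambda,\C).
\]
\end{lemma}
\begin{proof}
Put $\Omega=G(k)/G^1\Lambda$, a finite group. The $\Ext$ groups over $G(k)$ and $\bG$ are the $\Omega$-invariants in the $\Ext$ groups over $G^1\times\Lambda$ and $G^1$ respectively. Apply the K\"unneth formula to $G^1\times\Lambda$. Since $\Lambda$ is central, $\Omega$ acts trivially on $H^*(\Lambda,\C)=\bigwedge^*\Hom(\Lambda,\C)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{positive}]
(1) Let $I$ be induced from the representation $\rho$ of $M(k)$. Consider the unramified characters $\eta$ of $M(k)$ that are trivial on $\Lambda_G$ and on all compact subgroups of $M(k)/\Lambda_G$. They form a torus of dimension $\dim A_M-\dim A_G>0$. Let $I_\eta$ be induced from $\rho\otimes\eta$. By Mackey's formula, $\res I_\eta=\res I$.

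Let $\pi$ be irreducible of depth $\leq r$. For all but finitely many $\eta$, the cuspidal support of $\pi$ differs from that of the constituents of $I_\eta$. For such $\eta$ the action of the Bernstein center forces $\Ext^*_{\bG}(\pi,I_\eta)=0$. So $\langle\res\pi,\res I\rangle=0$ by \eqref{EP}. Irreducible representations that are not of depth $\leq r$ have $\res\pi=0$. Theorem \ref{main2} now shows that $\res I$ is orthogonal to all of $L^r$.

(2) Put $d=\dim A_G$. For $\pi_\rho,\pi_{\rho'}$ trivial on $\Lambda$, formula \eqref{OS} and Lemma \ref{kunneth} give
\begin{equation}\label{poincare}
(1+t)^d\sum_it^i\dim\Ext^i_{\bG}(\pi_\rho,\pi_{\rho'})
=\frac1{|\mathfrak R|}\sum_{w\in\mathfrak R}\det(1+tw\,|\,E)\,\tr\rho(w)\,\overline{\tr\rho'(w)} .
\end{equation}
For $-1<t<1$ every determinant here is positive, because $E$ is real and $w$ has finite order. So the right side is a positive semidefinite matrix in $(\rho,\rho')$. Divide by $(1+t)^d$ and let $t\to-1$. It follows that $\EP$ is positive semidefinite on the span of the irreducible tempered representations of $\bG$.

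By the Langlands classification, the Grothendieck group of $\bG$ is generated by irreducible tempered representations and by representations as in (1). By Theorem \ref{main2} and (1), the space $L^r\otimes\Q$ is therefore spanned modulo the radical by the vectors $\res\pi$ with $\pi$ tempered of depth $\leq r$. Now (2) follows from \eqref{EP}.

(3) Here $M=G$, the group $\mathfrak R$ is trivial, and $\dim E=d$. The assertion follows from \eqref{EP}, \eqref{poincare} and the vanishing stated after \eqref{OS}.
\end{proof}

\subsection{Unit vectors of positive degree}
For $a\in L^r$ define
\[
f_a=\sum_{\sigma\in\cS}\frac{(-1)^{\dim\sigma}}{\mu(K_\sigma)}\,\varepsilon_\sigma\,\overline{a_\sigma}\ \in\HH,
\]
each term being extended by zero outside $K_\sigma$. The definitions give
\begin{equation}\label{fa}
f_a(1)=\deg a,\qquad \tr V(f_a)=\langle a,\res V\rangle
\end{equation}
for every $V$ of finite length.

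\begin{proof}[Proof of Theorem \ref{main1}]
By Proposition \ref{positive}(2), $\bL^r=\bL^r(G)$ is a positive definite integral lattice. Let $\mathcal D$ be the set of isomorphism classes of irreducible square-integrable representations of depth $\leq r$. By Proposition \ref{positive}(3), the vectors $[\pi]$ for $\pi\in\mathcal D$ are orthonormal. In particular they are distinct, and $\mathcal D$ is finite.

Apply Harish-Chandra's Plancherel formula \cite{Wa} to $f_a$. Its continuous part is an integral of traces of properly induced representations. These traces vanish by \eqref{fa} and Proposition \ref{positive}(1). Writing $d(\pi)>0$ for the formal degree, we obtain
\begin{equation}\label{plancherel}
\deg a=\sum_{\pi\in\mathcal D}d(\pi)\,\langle a,\res\pi\rangle\qquad(a\in L^r).
\end{equation}
Thus $\deg$ factors through $\bL^r$, and $\deg[\pi]=d(\pi)$ for $\pi\in\mathcal D$. In particular $[\pi]\in D^r(G)$.

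Conversely, let $a\in D^r(G)$. By \eqref{plancherel} there is $\pi\in\mathcal D$ with $\langle a,[\pi]\rangle>0$. This number is an integer, so
\[
\langle a-[\pi],\,a-[\pi]\rangle=2-2\langle a,[\pi]\rangle\leq0 .
\]
Positive definiteness gives $a=[\pi]$.

It remains to prove \eqref{char}. The element $\gamma$ has a closed conjugacy class and a compact centralizer in $\bG$. So
\[
O_\gamma(f)=\int_{\bG}f(g^{-1}\gamma g)\,d\mu(g)
\]
is an invariant distribution, and $\gamma$ stabilizes only finitely many facets. Splitting the integral into cosets of $K_\sigma$ shows that the right side of \eqref{char} equals $\overline{O_\gamma(f_a)}$. If $a$ lies in the radical, this vanishes by \eqref{fa} and Lemma \ref{density}. So the right side of \eqref{char} does not depend on the lift. For the lift $\res\pi_a$, the identity \eqref{char} is the Lefschetz formula of \cite[III.4]{SS} and \cite[\S4]{MS1}.
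\end{proof}

\begin{remark}
By \eqref{fa} and Proposition \ref{positive}(3), any lift of $a\in D^r(G)$ gives a pseudo-coefficient $f_a$ of $\pi_a$. In particular, $\pi_a$ is the only irreducible tempered representation in which $f_a$ has non-zero trace.
\end{remark}

\begin{example}
The condition on the degree does more than fix a sign. Let $G=\mathrm{SL}_2$ and $r=0$, let $q$ be the order of the residue field, and give an Iwahori subgroup volume $1$. Consider the families whose components at the two vertices are $m\cdot1+n\cdot\mathrm{St}$ and $m'\cdot1+n'\cdot\mathrm{St}$. Condition (L2) reads $m+n=m'+n'$. Put $u=n-m$ and $u'=n'-m'$, so that $u\equiv u'\pmod 2$. Then
\[
\langle a,a\rangle=\frac{u^2+u'^2}{2},\qquad \deg a=\frac{q-1}{q+1}\cdot\frac{u+u'}2 .
\]
The vector $(u,u')=(1,1)$ gives the Steinberg representation. The unit vectors $\pm(1,-1)$ have degree $0$. They are the classes of the two constituents of the reducible unitary unramified principal series.
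\end{example}

\section{From unit vectors to Bernstein centers}\label{seccenter}
In this section we use the following result of \cite{Types}: \emph{every irreducible supercuspidal representation of a connected reductive group over $k$ is compactly induced from an open subgroup that is compact modulo the center.}

\subsection{Supercuspidal vectors}
\begin{theorem}\label{cusp}
For $a\in D^r(G)$ the following are equivalent.
\begin{enumerate}
\item The representation $\pi_a$ is supercuspidal.
\item There are a facet $\sigma$ and an irreducible character $\rho$ of $K_\sigma/U_\sigma$ such that $\langle a,b\rangle=(\rho,b_\sigma)_{K_\sigma}$ for all $b\in L^r$.
\item $a\in C^r(G)$.
\end{enumerate}
\end{theorem}

Condition (2) is a finite test on the tables of Remark \ref{tables}. To prove the theorem we must know that the inducing representation can be taken to have level $r$. We deduce this by a convexity argument in the spirit of Moy and Prasad \cite{MP}.

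\begin{lemma}\label{level}
Let $\pi$ be an irreducible supercuspidal representation of $\bG$ of depth $\leq r$. Then $\pi\cong\cInd_{K_\sigma}^{\bG}\rho$ for some facet $\sigma$ and some irreducible representation $\rho$ of $K_\sigma/U_\sigma$.
\end{lemma}
\begin{proof}
Call $(J,W)$ a \emph{datum} if $J$ is a compact open subgroup, $W\subset\pi$ is $J$-stable, and $\pi=\bigoplus_{g\in\bG/J}gW$. Data exist by \cite{Types}. Since $\pi$ is irreducible, $W$ is irreducible and occurs in $\pi|_J$ with multiplicity one. Put
\[
Y_s(W)=\{y\in\X:U_y^{(s)}\text{ fixes }W\text{ pointwise}\},\qquad s(W)=\inf\{s\geq0:Y_s(W)\neq\emptyset\}.
\]
The set $Y_s(W)$ is $J$-stable, and it is closed and convex by (U2). If it is non-empty, it contains a $J$-fixed point $y$, by the Bruhat--Tits fixed point theorem. The span $W'$ of $K_yW$ then gives a datum $(K_y,W')$ that is fixed by $U_y^{(s)}$.

\emph{Step 1: there is a datum of minimal level.} Fix an integer $s_0$ larger than $s(W)$ for some datum. Up to conjugacy there are finitely many data $(K_y,W')$ fixed by $U_y^{(s_0)}$. Indeed, there are finitely many conjugacy classes of pairs $(K_y,U_y^{(s_0)})$, and $W'$ is an isotypic component of the finite-dimensional space of $U_y^{(s_0)}$-fixed vectors. By the previous paragraph, the infimum $s$ of all the numbers $s(W)$ is therefore attained by some datum $(J,W)$.

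The sets $Y_t(W)\cap\X^J$, for $t>s$, are non-empty, compact and nested. Let $x$ be a common point. By (U1) we have $x\in Y_s(W)$. So we may assume that $J=K_x$ and that $U_x^{(s)}$ fixes $W$.

\emph{Step 2: $s\leq r$.} Suppose that $s>r$. Some non-zero vector of $\pi$ is fixed by a group $U_v^{(r)}$. Take a non-zero component of this vector in $\bigoplus gW$ and translate $v$ accordingly. We find that $U_v^{(r)}\cap K_x$ fixes a non-zero vector of $W$.

Choose $t$ with $\max(r,s/2)\leq t<s$, and put $A=U_x^{(t)}$. By (U1), $A$ is normal in $K_x$ and $A/U_x^{(s)}$ is abelian. Hence $W$ contains a character $\eta$ of $A$ that is trivial on both $U_x^{(s)}$ and $A\cap U_v^{(r)}$. Let $W_\eta$ be its eigenspace and $J_\eta$ its stabilizer in $K_x$. By Clifford theory, $(J_\eta,W_\eta)$ is a datum.

In an apartment containing $x$ and $v$, put $y=x+\epsilon(v-x)$. The values $\psi(x)$ of the affine roots form a discrete set. So we may choose first $\epsilon>0$ and then $0<\delta\leq s-t$ so small that
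\[
\psi(y)>s-\delta\quad\Longrightarrow\quad \psi(x)>s\ \text{ or }\ \psi(v)\geq\psi(x)=s .
\]
In the first case $U_\psi\subset U_x^{(s)}$, and in the second $U_\psi\subset A\cap U_v^{(r)}$. We also have $H_{(s-\delta)+}\subset A\cap U_v^{(r)}$. By (U2), it follows that $U_y^{(s-\delta)}\subset\ker\eta$. Thus $s(W_\eta)\leq s-\delta$, which contradicts the minimality of $s$.

Hence $U_\sigma$ fixes $W$, where $\sigma=\sigma(x)$. Take for $\rho$ the span of $K_\sigma W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cusp}]
Assume (1), and write $\pi_a=\cInd_{K_\sigma}^{\bG}\rho$ as in Lemma \ref{level}. This representation is projective. For $V$ of finite length, \eqref{EP} therefore gives
\[
\langle a,\res V\rangle=\dim\Hom_{\bG}(\pi_a,V)=(\rho,(\res V)_\sigma)_{K_\sigma}.
\]
By Theorem \ref{main2} this identity extends to all of $L^r$, which proves (2).

Clearly (2) implies (3).

Suppose that (1) fails. Then $\pi_a$ is a subquotient of a properly induced representation $I$ as in Proposition \ref{positive}(1). The family $b=\res I-\res\pi_a$ is effective, and $\langle a,b\rangle=0-1<0$. So (3) fails.
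\end{proof}

\subsection{The depth-$r$ center}
By Bernstein's theorem \cite{Ber}, the center of the category of representations of $G(k)$ is the algebra of regular functions on the variety of conjugacy classes of pairs $(M,\pi)$. Here $M$ is a Levi subgroup and $\pi$ is an irreducible supercuspidal representation of $M(k)$. The variety structure is induced by the action of $X(M)$.

We let $\ZZ^r(G)$ be the factor corresponding to the pairs with $\pi$ of depth $\leq r$. For split $G$ this is the depth-$r$ center of \cite{BC}, since parabolic induction preserves depth \cite[Theorem 5.2]{MP}.

A character $\eta\in X_\Lambda(M)$ acts on $L^r(M)$ by $(a_\sigma)\mapsto(\eta\,a_\sigma)$. The group $\mathrm W_M$ preserves $\Lambda_M$ and acts on $L^r(M)$ by transport of structure. Both actions preserve the form, the degree and the effective families, and both commute with $\res$. So they preserve $C^r(M)$, and we have $\pi_{\eta a}=\pi_a\otimes\eta$ and $\pi_{wa}={}^w\pi_a$. On $C^r(M)\times X(M)$ we use the actions
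\[
\eta\cdot(a,\omega)=(\eta a,\eta^{-1}\omega),\qquad w\cdot(a,\omega)=(wa,{}^w\omega).
\]

\begin{proof}[Proof of Theorem \ref{main3}]
The first assertion is part of Theorem \ref{cusp}. Apply it to each Levi subgroup $M$. Then $(a,\omega)\mapsto\pi_a\otimes\omega$ maps $C^r(M)\times X(M)$ onto the set of irreducible supercuspidal representations of $M(k)$ of depth $\leq r$.

Suppose that $\pi_a\otimes\omega\cong\pi_{a'}\otimes\omega'$. Restricting to $\Lambda_M$ shows that $\eta=\omega/\omega'$ lies in $X_\Lambda(M)$. Then $a'=\eta a$ by Theorem \ref{main1}. So the fibers of the map are exactly the $X_\Lambda(M)$-orbits.

The resulting bijection is equivariant for $X(M)$ and for $\mathrm W_M$. Each connected component on either side is a quotient of $X(M)$ by a finite stabilizer. Hence the bijection is a $\mathrm W_M$-equivariant isomorphism of varieties, and Bernstein's theorem gives the stated isomorphism. It sends $z\in\ZZ^r(G)$ to the function whose value at $(a,\omega)$ is the scalar by which $z$ acts on the normalized induction of $\pi_a\otimes\omega$.
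\end{proof}

\subsection{Depth-$r$ Deligne--Lusztig parameters}
Finally, let $G$ be split and simply connected, with $p$ large as in \cite{BC}. The formulas of \cite[\S5.4]{BC} assign a parameter $\theta(\rho)$ to every irreducible character $\rho$ of $P/P_r^+$. For $r>0$ one applies them to any character of $P_r/P_r^+$ occurring in $\rho$.

By \cite[\S5]{BC}, each parameter $\theta$ gives an idempotent of $\ZZ^r(G)$. It acts on $V^{P_r^+}$ as the projection to the constituents $\rho$ with $\theta(\rho)=\theta$. On an irreducible $\pi$ of depth $\leq r$, exactly one of these idempotents acts by $1$. We denote the corresponding parameter by $\theta(\pi)$. For $a\in L^r$, let $a^\theta$ be the family obtained by keeping in each component only the characters $\rho$ with $\theta(\rho)=\theta$.

\begin{proposition}
The maps $a\mapsto a^\theta$ define an orthogonal decomposition of $L^r$. If $a\in L^r$ lifts an element of $D^r(G)$, then $\theta(\pi_a)$ is the unique $\theta$ with $\langle a^\theta,a^\theta\rangle\neq0$.
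\end{proposition}
\begin{proof}
For irreducible $\pi$ of depth $\leq r$, the family $(\res\pi)^\theta$ equals $\res\pi$ if $\theta=\theta(\pi)$ and is $0$ otherwise. By Theorem \ref{main2}, the map $a\mapsto a^\theta$ therefore preserves $L^r\otimes\Q$. It preserves integrality, so it preserves $L^r$. Orthogonality is clear from \eqref{form}, because every $\varepsilon_\sigma$ is trivial here. In particular the decomposition passes to $\bL^r$, where the class of $a$ is $[\pi_a]$. This class lies in the summand indexed by $\theta(\pi_a)$.
\end{proof}

Thus the parameters of \cite{BC} label orthogonal summands of the lattice. Within each summand, the unit vectors of positive degree are the individual discrete series representations with that parameter.

\end{document}
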